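\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Blow-up for compressible Euler equations]
{On the Blow-up for Compressible Euler Equations with Disturbances of Arbitrary Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a polytropic gas in $\R^n$, $n=2,3$, which is initially at rest outside a ball, with or without scattering damping. The blow-up theorems of Sideris require either a large outgoing momentum or a compression at the edge of the disturbance.

We show that one inequality between mass and energy is enough. In particular, if there is no damping, $\gamma\le 1+2/n$ and the entropy is nowhere below its ambient value, then every disturbance with positive excess energy blows up, whatever its size, shape and vorticity. The range of $\gamma$ is sharp. For weak solutions, we prove that the front of such a disturbance outruns sound at least at the rate predicted by Landau. Finally, every radially symmetric disturbance which is not static blows up, with no sign or size condition.
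\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the breakdown of smooth solutions to the compressible Euler equations
\begin{equation}\label{main}
\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\nabla p+a(t)\rho u=0,\\
&S_t+u\cdot\nabla S=0,
\end{aligned}
\qquad x\in\R^n,\quad t>0.
\end{equation}
Here $n\in\{2,3\}$ and $p=\rho^\gamma e^S/\gamma$ with $\gamma>1$. The coefficient $a$ is continuous, nonnegative and integrable on $[0,\infty)$. The case of main interest is $a=0$. The initial data are of class $C^1$ and satisfy
\begin{equation}\label{data}
\rho_0>0,\qquad (\rho_0,u_0,S_0)=(1,0,0)\quad\hbox{for }|x|\ge R.
\end{equation}
Thus the ambient pressure is $1/\gamma$ and the ambient sound speed is $1$.

A classical solution is a $C^1$ solution with $\rho>0$, and $T_*$ denotes its lifespan. We call the data \emph{static} if $u_0\equiv0$ and $p_0\equiv1/\gamma$. The problem is to decide which other data have $T_*<\infty$.

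We first recall what is known. For isentropic flow in one dimension, any compression leads to blow-up; see Lax \cite{Lax} and, for large data, Chen, Pan and Zhu \cite{CPZ}. In three dimensions, John \cite{Jo} found model wave equations whose nontrivial compactly supported solutions blow up with no restriction on size or shape. It is natural to ask for a result of this kind in gas dynamics.

The basic theorems for (\ref{main}) with $n=3$ are due to Sideris \cite{Si}; see Rammaha \cite{Ra} for $n=2$. The first theorem of \cite{Si} assumes that
\begin{equation}\label{sid}
\int(\rho_0-1)\,dx\ge0,\qquad
M:=\int(\rho_0e^{S_0/\gamma}-1)\,dx\ge0,
\end{equation}
and that $\int x\cdot\rho_0u_0\,dx$ is so large that the flow is somewhere supersonic. The second allows small data, but the gas must be compressed and outgoing, on average, in an outer shell of the disturbance. Jin and Zhou \cite{JZ} and Lai and Schiavone \cite{LS} used instead a positivity condition on exponentially weighted integrals of the data. The paper \cite{LS} includes damping.

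Much more precise information is available in perturbative regimes. We mention Alinhac \cite{Al} and Godin \cite{Go} for small symmetric data, and \cite{CM,LuS,BSV,KWYY} for shock formation without symmetry. For large radial data, Cai, Chen and Wang \cite{CCW} proved blow-up of supersonic expanding waves which contain a strong compression.

Some hypothesis cannot be avoided, because there are steady vortices with compact support (Remark \ref{rem:sharp}). Our aim is to show that it can be expressed through mass and energy. Put
\[
\sigma=e^{S/\gamma},\qquad \theta=\rho\sigma=(\gamma p)^{1/\gamma},\qquad
P(\theta)=\frac{\theta^\gamma-1}{\gamma}-(\theta-1).
\]
The function $P$ is positive except at $\theta=1$. The relative energy is
\[
E(t)=\int\Big(\frac{\rho|u|^2}{2}+\frac{P(\theta)}{\gamma-1}\Big)dx,
\]
and $E(0)=0$ only for static data. The physical \emph{excess energy} of the data is
\[
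\mathcal E=\int\Big(\frac{\rho_0|u_0|^2}{2}+\frac{p_0-1/\gamma}{\gamma-1}\Big)dx
=E(0)+\frac{M}{\gamma-1}.
\]

\begin{thm}\label{thm:main}
Assume (\ref{data}), and set $\sigma_*=\min e^{S_0/\gamma}$ and $\kappa=\min\{\gamma-1,\,2\sigma_*/n\}$. If
\begin{equation}\label{crit}
M+\kappa e^{-2\|a\|_{L^1}}E(0)>0,
\end{equation}
then $T_*<\infty$. In particular, $T_*<\infty$ in each of the following cases:

(i) $M\ge0$ and the data are not static;

(ii) $a=0$, $\gamma\le1+2/n$, $S_0\ge0$ and $\mathcal E>0$.
\end{thm}

By (i), the second inequality in (\ref{sid}) is the only hypothesis needed in the first theorem of Sideris, once static data are excluded. For example, every nonzero compactly supported velocity field in a gas of uniform pressure leads to blow-up.

In case (ii) we can also say what happens at later times. Landau \cite{La} predicted that the leading shock runs ahead of the sound front by a distance of order $\sqrt{\log t}$ if $n=3$, and $t^{1/4}$ if $n=2$. Ginsberg and Rodnianski \cite{GR} studied his law for perturbations of weak irrotational shocks. We obtain the lower bound for general flows.

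Let $a=0$. By a weak solution we mean locally bounded functions $\rho\ge0$, $u$, $p$ on $[0,\infty)\times\R^n$ which satisfy the conservation laws of mass, momentum and total energy, with the given data, in the sense of distributions. Define
\[
D(T)=\inf\{D\ge R:\ (\rho,u,p)=(1,0,1/\gamma)\hbox{ a.e. for }|x|\ge t+D,\ t\le T\}.
\]

\begin{thm}\label{thm:weak}
Let $a=0$, $\gamma\le1+2/n$ and $\mathcal E>0$. For every global weak solution with data (\ref{data}) and with $p\ge\rho^\gamma/\gamma$, there is $c>0$ such that, for all large $T$,
\[
D(T)\ge c\sqrt{\log T}\quad(n=3),\qquad D(T)\ge cT^{1/4}\quad(n=2).
\]
\end{thm}

The condition $p\ge\rho^\gamma/\gamma$ means $S\ge0$, which is the minimum entropy principle for data with $S_0\ge 0$. Our last result settles the radial case completely.

\begin{thm}\label{thm:rad}
Let $a=0$ and $\gamma>1$. Assume (\ref{data}), with $\rho_0,S_0$ radial and $u_0=v_0(|x|)x/|x|$. Then $T_*=\infty$ if and only if the data are static.
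\end{thm}

\begin{rem}\label{rem:sharp}
There exist $v,\Pi\in C_0^\infty(\R^n)$, $v\not\equiv0$, such that
\[
\dv v=0,\qquad v\cdot\nabla v+\nabla\Pi=0,\qquad v\cdot\nabla\Pi=0.
\]
For $n=2$ one takes a circular flow, and for $n=3$ this is Gavrilov's theorem \cite{Ga}. The classical substitution (cf.\ \cite{MP})
\[
p=1/\gamma+\e^2\Pi,\qquad \rho=(\gamma p)^{1/\gamma},\qquad u=\e v/\sqrt\rho,\qquad S=0
\]
gives a steady solution of (\ref{main}) with $a=0$ for small $\e$. Since $\int|v|^2dx=-n\int\Pi\,dx$, it has
\[
\mathcal E=\e^2\Big(\frac12-\frac1{n(\gamma-1)}\Big)\|v\|_{L^2}^2,\qquad
\lim_{\e\to0}\frac{M}{E(0)}=-\frac2n.
\]
Hence Theorem \ref{thm:main} (ii) and Theorem \ref{thm:weak} fail for every $\gamma>1+2/n$. At $\gamma=1+2/n$ they fail for some nonstatic data with $\mathcal E=0$. When $a=0$, $S_0=0$ and $\gamma\ge1+2/n$, the constant $\kappa$ in (\ref{crit}) cannot be increased. The restriction $n\le3$ is also necessary, since small irrotational isentropic flows are global for $n\ge4$ by \cite{Kl}.
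\end{rem}

\begin{rem}
We do not determine the type of the first singularity. We also leave open whether every nonstatic irrotational isentropic flow blows up when it is large, has no symmetry and violates (\ref{crit}).
\end{rem}

The method for Theorem \ref{thm:main} comes from the work of Wakasa and Yordanov \cite{WY1,WY2} on critical semilinear wave equations. They use the test functions $e^{-\lambda t}\int e^{\lambda x\cdot\omega}d\omega$ of \cite{YZ} for all small $\lambda$ at once. An integrable damping is absorbed into an ordinary differential equation whose solutions are estimated uniformly in $\lambda$, and the result is integrated against a power of $\lambda$.

For the Euler equations, each fixed $\lambda$ gives a Riccati inequality, as in \cite{JZ,LS}. We read this inequality as an a priori bound for a global solution. We then integrate the bound in $\lambda$ against a measure which concentrates at $\lambda=0$. In the limit, the linear terms become $M$ and the nonlinear terms are bounded below by the energy. The number $1+2/n$ enters as it does in virial arguments for a gas of finite mass \cite{Xi}.

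\section{Test Functions}

Throughout the paper, $m=(n-1)/2$ and $\beta=(\gamma+1)/(2\gamma)\in(1/2,1)$. We start with some standard facts.

\begin{lem}\label{lem:basic}
Every classical solution has the following properties:

(i) $(\rho,u,S)=(1,0,0)$ for $|x|\ge t+R$;

(ii) $\int(\theta-1)dx=M$ and $\sigma_*\le\sigma\le\max e^{S_0/\gamma}$;

(iii) $e^{-2\|a\|_{L^1}}E(0)\le E(t)\le E(0)$.
\end{lem}

\begin{proof}
On compact sets, $\theta_t+\dv u$, $u_t+\nabla\theta$ and $S_t$ are $O(|\theta-1|+|u|+|S|)$. The energy estimate on backward cones of slope one gives (i). Claim (ii) follows from $\theta_t+\dv(\theta u)=0$ and the transport of $S$. The integrand $\eta$ of $E$ satisfies
\begin{equation}\label{flux}
\eta_t+\dv\big((\eta+p-1/\gamma)u\big)=-a\rho|u|^2.
\end{equation}
Thus $-2aE\le E'\le0$, which gives (iii).
\end{proof}

We will also use an elementary inequality. If $\theta\ge0$, $0\le\rho\le C_0\theta$ and $w\in\R$, then
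\begin{equation}\label{point}
|\theta-1|+\rho|w|\le C(Q^{1/2}+Q^\beta)\quad\hbox{whenever }Q\ge P(\theta)+\rho w^2.
\end{equation}
Indeed, $P\ge c(\theta-1)^2$ for $\theta\le2$, $P\ge c\theta^\gamma$ for $\theta\ge2$, and $\rho|w|\le(C_0\theta Q)^{1/2}$.

Let $d\omega$ be the surface measure on $\Sp^{n-1}$, normalized to have mass one. We write
\[
w=u\cdot\omega,\qquad \tau=t+R+1,\qquad h=\tau-x\cdot\omega.
\]
Note that $1\le h\le2\tau$ for $|x|\le t+R$. Given $\lambda>0$ and a function $f(t,x,\omega)$, set
\[
\av{f}(t)=\int_{\Sp^{n-1}}\int_{\R^n}e^{-\lambda h}f\,dx\,d\omega.
\]
The function $\varphi(x)=\int e^{x\cdot\omega}d\omega=\int\cosh(x\cdot\omega)\,d\omega$ satisfies
\begin{equation}\label{phi}
\Delta\varphi=\varphi,\qquad 1\le\varphi(x)\le C(1+|x|)^{-m}e^{|x|},\qquad \nabla^2\varphi\ge \frac1n\,{\rm Id}.
\end{equation}

\begin{lem}\label{lem:ric}
Fix $\lambda>0$, and let $Q(t,x,\omega)\ge0$ vanish for $|x|>t+R$. Suppose that $G\in C^1([t_1,T))$ satisfies $G(t_1)>0$ and
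\[
G'\ge c_0\av{Q},\qquad G\le C_0\av{Q^{1/2}+Q^\beta}
\]
with positive constants $c_0,C_0$. Then
\[
\int_{t_1}^T(1+t)^{-m}dt\le C\Big(1+\frac1{G(t_1)}\Big),
\]
where $C=C(\lambda,R,\gamma,c_0,C_0)$. In particular, $T<\infty$.
\end{lem}

\begin{proof}
By (\ref{phi}), $V:=\av{{\bf 1}_{|x|\le t+R}}\le C(1+t)^m$. Put $H=(1+t)^mG'$. H\"older's inequality and $1-\beta<\beta$ give
\[
G\le C_0\big(V^{1/2}\av{Q}^{1/2}+V^{1-\beta}\av{Q}^\beta\big)\le C(H^{1/2}+H^\beta).
\]
Since $G\ge G(t_1)>0$, we obtain $(1+t)^mG'\ge c\min\{G^2,G^{1/\beta}\}$. We separate variables and use $1<1/\beta<2$. The last claim holds because $m\le1$.
\end{proof}

The damping is handled by the next lemma, an analogue of Lemma 2.3 in \cite{WY2}. It is essential that the bounds do not depend on $\lambda$.

\begin{lem}\label{lem:ode}
Let $\alpha(t)=\int_t^\infty a(s)ds$. For every $\lambda>0$, the system
\begin{equation}\label{ode}
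Z'=\lambda(Z-Y),\qquad Y'=aY-\lambda(Z-Y)
\end{equation}
has a solution on $[0,\infty)$ such that $e^{-\alpha(t)}\le Y(t)\le Z(t)\le1$.
\end{lem}

The proof is postponed to Section \ref{sec:ode}. The function $y=e^{-\lambda t}Y$ solves the adjoint equation $y''-(ay)'=\lambda^2y$ of \cite{WY2}.

\section{Proof of Theorem \ref{thm:main}}

We assume that $T_*=\infty$ and show that (\ref{crit}) fails. Let $\chi(t,\cdot)$ be the indicator function of $\{S(t,\cdot)\ne0\}$, and define
\[
Q=P(\theta)+\rho w^2+\chi\rho,\qquad K=P(\theta)+\rho w^2+(\sigma-1)\rho w.
\]
Both functions vanish for $|x|>t+R$, and each term of $K$ is $O(Q)$.

\begin{prop}\label{prop:apriori}
There are constants $t_0\ge0$ and $C$ such that, for all $\lambda>0$ and $t_1\ge t_0$,
\begin{gather}
\lambda\int_{t_0}^\infty\av{Q}dt\le Ce^{-\lambda},\label{ap1}\\
Me^{-\lambda}+\lambda\int_{t_1}^\infty\av{K}dt\le\big(C\alpha(t_1)+C_1\lambda\big)e^{-\lambda}.\label{ap2}
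\end{gather}
Here $C_1$ may depend on $t_1$, but not on $\lambda$.
\end{prop}

\begin{proof}
We have $p-1/\gamma=P+\theta-1$. The equations for $\theta$ and $\rho u$ therefore give
\begin{align*}
\av{\theta-1}'&=\lambda\av{\theta w-(\theta-1)},\\
\av{\rho w}'&=\lambda\av{\rho w^2+P+\theta-1-\rho w}-a\av{\rho w}.
\end{align*}
Take $Y,Z$ from Lemma \ref{lem:ode} and put $F=Z\av{\theta-1}+Y\av{\rho w}$. By (\ref{ode}) and $\theta-\rho=(\sigma-1)\rho$,
\begin{equation}\label{Fprime}
F'=\lambda\av{Y(P+\rho w^2)+Z(\sigma-1)\rho w}.
\end{equation}

The last term has no sign, so we correct $F$ by $N=\av{\chi(1+\sigma)\rho}$. The flow preserves $\chi$, $\sigma$ and the measure $\rho\,dx$, and $\dot h=1-w$ along particle paths. Hence $N'=\lambda\av{\chi(1+\sigma)\rho(w-1)}$. For $G=F-N$ we find
\[
G'=\lambda\av{YP+Y(1-\chi)\rho w^2+\chi\rho\big[Yw^2+Z(\sigma-1)w-(1+\sigma)(w-1)\big]}.
\]
When $Y=Z=1$, the square bracket equals $(w-1)^2+\sigma\ge c(1+w^2)$. In general it differs from this value by at most $C\alpha(t)(1+w^2)$. So there are $t_0$ and $c>0$, independent of $\lambda$, such that
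\begin{equation}\label{Gprime}
G'\ge c\lambda\av{Q}\quad\hbox{for }t\ge t_0.
\end{equation}
Moreover, (\ref{point}) and $\rho\le\theta/\sigma_*$ give
\[
G\le F\le\av{|\theta-1|+\rho|w|}\le C\av{Q^{1/2}+Q^\beta}.
\]
Since the solution is global, Lemma \ref{lem:ric} forces
\[
G(t)\le0\quad\hbox{for all }t\ge t_0.
\]
As $h\ge1$, we have $|G(t_0)|\le Ce^{-\lambda}$. Integration of (\ref{Gprime}) now proves (\ref{ap1}).

By (\ref{ap1}), both $F'$ and $N$ are integrable on $[t_0,\infty)$. Thus $F$ has a limit at infinity, and this limit is nonpositive because $F\le N$. We integrate (\ref{Fprime}) over $[t_1,\infty)$ and replace $Y,Z$ by $1$. Estimating the error by (\ref{ap1}), we get
\[
F(t_1)+\lambda\int_{t_1}^\infty\av{K}dt\le C\alpha(t_1)e^{-\lambda}.
\]
Finally, $|e^{-\lambda h}-e^{-\lambda}|\le2\lambda\tau e^{-\lambda}$ and $\int w\,d\omega=0$. Therefore
\[
|F(t_1)-Me^{-\lambda}|\le\big(|M|\alpha(t_1)+C_1\lambda\big)e^{-\lambda},
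\]
and (\ref{ap2}) follows.
\end{proof}

Let $0<q<1$. We multiply (\ref{ap2}) by $\lambda^{q-1}/\Gamma(q)$ and integrate over $\lambda>0$. Fubini's theorem applies by (\ref{ap1}), and we obtain
\begin{equation}\label{sup}
M+q\int_{t_1}^\infty\!\!\iint h^{-1-q}K\,dx\,d\omega\,dt\le C\alpha(t_1)+C_1q.
\end{equation}
The same integral with $Q$ in place of $K$ is finite, so all integrals below converge absolutely.

\begin{prop}\label{prop:lower}
With $\tau_1=t_1+R+1$, the second term in (\ref{sup}) is at least
\[
\kappa e^{-2\|a\|_{L^1}}E(0)\,\tau_1^{-q}
-\big(1-(2\tau_1)^{-q}\big)\int|e^{S_0/\gamma}-1|\rho_0\,dx.
\]
\end{prop}

\begin{proof}
We split $K$ into three parts:
\[
K=\big(P+\min\{\sigma,1\}\rho w^2\big)+(\sigma-1)_+\rho w+(1-\sigma)_+\rho(w^2-w).
\]
By convexity,
\begin{equation}\label{conv}
\tfrac12\big((\tau-x\cdot\omega)^{-1-q}+(\tau+x\cdot\omega)^{-1-q}\big)\ge\tau^{-1-q}.
\end{equation}
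The first part of $K$ is nonnegative and even in $\omega$. Also $\int w^2d\omega=|u|^2/n$ and $\min\{\sigma,1\}\ge\sigma_*$. Its contribution is thus at least
\[
q\int_{t_1}^\infty\tau^{-1-q}\int\Big(P+\frac{\sigma_*}{n}\rho|u|^2\Big)dx\,dt
\ge\kappa e^{-2\|a\|_{L^1}}E(0)\,\tau_1^{-q}.
\]

For the other two parts we use Lagrangian coordinates. Consider a particle with $\sigma\ne1$. It stays in $|x|\le t+R$, and along its path
\[
w=1-\dot h,\qquad w^2-w=\dot h^2-\dot h,\qquad
q\int_{t_1}^{t_2}h^{-1-q}\dot h\,dt\le h(t_1)^{-q}\le1.
\]
By (\ref{conv}), $\int h^{-1-q}d\omega\ge\tau^{-1-q}$. Furthermore, $\int\dot h\,d\omega=1$ and
\[
\int h^{1+q}d\omega\le(2\tau)^q\int h\,d\omega=2^q\tau^{1+q}.
\]
The Cauchy--Schwarz inequality then gives $\int h^{-1-q}\dot h^2d\omega\ge2^{-q}\tau^{-1-q}$. Consequently, for both $f=w$ and $f=w^2-w$,
\[
q\int_{t_1}^{t_2}\!\!\int h^{-1-q}f\,d\omega\,dt\ge2^{-q}q\int_{t_1}^{t_2}\tau^{-1-q}dt-1.
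\]
We integrate over the initial positions with the weights $(\sigma-1)_+\rho_0$ and $(1-\sigma)_+\rho_0$, respectively. The claim follows as $t_2\to\infty$.
\end{proof}

Insert Proposition \ref{prop:lower} in (\ref{sup}). Letting first $q\to0$ and then $t_1\to\infty$, we arrive at
\[
M+\kappa e^{-2\|a\|_{L^1}}E(0)\le0.
\]
This proves the main assertion and case (i). In case (ii), $\kappa=\gamma-1$ and the left side of (\ref{crit}) equals $(\gamma-1)\mathcal E$. \qed

\section{Proof of Theorem \ref{thm:weak}}

The function $D$ is nondecreasing. We may assume that it is finite and that
\begin{equation}\label{sub}
\liminf_{t\to\infty}D(t)/t=0,
\end{equation}
since otherwise there is nothing to prove. As usual, we take $\rho$ and $\rho u$ to be weakly continuous in time. Set
\[
M_0=\int(\rho_0-1)dx,\qquad \widetilde P=p-1/\gamma-(\rho-1)\ge P(\rho)\ge0.
\]
Conservation of mass and energy gives, for almost every $t$,
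\begin{equation}\label{cons}
\int\Big(\frac{\gamma-1}{2}\rho|u|^2+\widetilde P\Big)dx=(\gamma-1)\mathcal E-M_0.
\end{equation}
For a smooth solution of $\psi_{tt}=\Delta\psi$, define
\[
J[\psi](t)=\int\big(\rho u\cdot\nabla\psi-(\rho-1)\psi_t\big)dx.
\]
The mass and momentum equations imply
\begin{equation}\label{J}
J[\psi]'=\int\big(\rho\,\nabla^2\psi(u,u)+\widetilde P\Delta\psi\big)dx.
\end{equation}
We will also use the solutions
\[
\psi^\nu_z=\int(x\cdot\omega-t-z)_+^\nu\,d\omega,\qquad J_\nu(t,z)=J[\psi_z^\nu](t),
\]
where $y_+^0$ is the Heaviside function. To apply (\ref{J}) to them, we smooth in $z$ and pass to the limit. They are locally Lipschitz in all cases used below, so their first derivatives converge boundedly almost everywhere.

\medskip
\emph{Step 1: a positive moment.}
Take $\psi=\lambda^{-1}e^{-\lambda t}\varphi(\lambda x)$. Since $(\gamma-1)/2\le1/n$, formulas (\ref{phi}), (\ref{cons}) and (\ref{J}) yield
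\[
J[\psi](t)\ge J[\psi](0)+(1-e^{-\lambda t})\big((\gamma-1)\mathcal E-M_0\big).
\]
As $\lambda\to0$, we have $J[\psi](0)\to M_0$. Hence $J[\psi](t)>0$ for some $\lambda$ and $t$. Because
\[
J[\psi](t)=\lambda\int_\R e^{\lambda z}J_1(t,z)\,dz,
\]
there is $z_0$ with $g:=J_1(t,z_0)>0$. The function $\psi^1_{z_0}$ is convex in $x$, so $J_1(\cdot,z_0)\ge g$ at all later times.

\medskip
\emph{Step 2: a lower bound for $I:=J_{1-m}$.}
Write $r=|x|$ and let $b=t+z\ge1$. The variable $y=x\cdot\omega/r$ has density $c_n(1-y^2)^{m-1}$ on $(-1,1)$. The substitution $y=b/r+s(1-b/r)$ gives
\[
\psi_z^{1-m}=r^{-m}(r-b)_+f(b/r),
\]
where
\[
f(\xi)=c_n\int_0^1s^{1-m}(1-s)^{m-1}\big(1+\xi+s(1-\xi)\big)^{m-1}ds
\]
is smooth and positive on $[0,1]$. Thus the first derivatives of $\psi^{1-m}_z$ are $O(r^{-m})$. Its spatial Hessian is a nonnegative measure on $r=b$, plus a term $O(r^{-1-m})$ supported in $r\ge b$. From (\ref{cons}) and (\ref{J}) we get
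\begin{equation}\label{almost}
I(t',z)\ge I(t,z)-C(t+z)^{-m}\quad\hbox{for }t'\ge t.
\end{equation}

Next, $y_+=c\int_0^\infty s^{m-1}(y-s)_+^{1-m}ds$ with some $c>0$. Therefore, for large $t$,
\[
g\le J_1(t,z_0)=c\int_{z_0}^{D(t)}(z-z_0)^{m-1}I(t,z)\,dz.
\]
It follows that $I(t,z)\ge cg(D(t)-z_0)^{-m}$ for some $z\ge z_0$. By (\ref{sub}), there is a time $t_1$ at which this lower bound exceeds $C(t_1+z_0)^{-m}$. Then (\ref{almost}) provides $z_1$ and $I_0>0$ such that
\begin{equation}\label{I0}
I(t,z_1)\ge I_0\quad\hbox{for all }t\ge t_1.
\end{equation}

\medskip
\emph{Step 3: the Riccati inequality.}
Fix a large $T$ and put $L=1+D(T)+|z_1|$. We may assume that $\max\{t_1,3L\}\le\sqrt T$. For $\sqrt T\le t\le T$, let
\[
\Sigma_t=\{t+z_1\le r\le t+D(T)\},\qquad
W(t)=\int_{\Sigma_t}(\rho v^2+\widetilde P)\,dx,
\]
where $v=u\cdot x/r$. The shell $\Sigma_t$ has volume at most $CLt^{2m}$, and $W$ is bounded by (\ref{cons}). We apply (\ref{point}) with $\rho$ in place of $\theta$, and then H\"older's inequality. For $z\ge z_1$ and almost every $t$, this gives
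\[
|I(t,z)|\le Ct^{-m}\big((Lt^{2m}W)^{1/2}+(Lt^{2m})^{1-\beta}W^\beta\big)\le C(LW)^{1/2}.
\]
Consider
\[
H(t)=J_{2-m}(t,z_1)=(2-m)\int_{z_1}^{D(T)}I(t,z)\,dz.
\]
The last estimate and (\ref{I0}) show that $I_0^2/L+H^2/L^3\le CW$.

The test function $\phi=\psi_{z_1}^{2-m}$ is radial, convex in $x$ and of class $C^{1,1}$. With $b=t+z_1$ and $r>b$, we have $\phi_{rr}=b^2/(2r^3)$ if $n=3$, and
\[
\phi_{rr}=\frac{3}{4\pi\sqrt r}\int_{b/r}^1\frac{y^2\,dy}{\sqrt{(y-b/r)(1-y^2)}}
\]
if $n=2$. Since $b/r\ge1/2$ on $\Sigma_t$, in both cases $\phi_{rr}\ge ct^{-m}$ there. Hence (\ref{J}) gives
\[
H'\ge ct^{-m}W\ge ct^{-m}\big(I_0^2/L+H^2/L^3\big),
\]
with $c$ independent of $T$. We conclude that
\[
\int_{\sqrt T}^Tt^{-m}dt\le C\int_\R\frac{dH}{I_0^2/L+H^2/L^3}=\frac{C\pi L^2}{I_0}.
\]
The left side is comparable to $\log T$ for $n=3$ and to $\sqrt T$ for $n=2$. \qed

\section{Proof of Theorem \ref{thm:rad}}

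Static data give stationary solutions. Conversely, suppose that $T_*=\infty$. By uniqueness, the solution is radial, with $u=v(t,r)x/r$. Let $R_1=R+1$. We first show that no wave ever crosses the sphere $r=R_1$. A compression would make characteristics meet, while a rarefaction would need infinite energy.

\begin{prop}\label{prop:silent}
For all $t\ge0$ and $r\ge R_1$, we have $(\rho,v,S)=(1,0,0)$.
\end{prop}

\begin{proof}
Otherwise there is a largest $t_0<\infty$ such that the claim holds for $t\le t_0$. Let $c_s=\sqrt{\gamma p/\rho}$ be the sound speed. For a small $\delta>0$ and $0\le\mu\le\delta$, define the outgoing characteristics by
\[
\dot r_\mu=v+c_s,\qquad r_\mu(t_0+\mu)=R_1.
\]
Let $\Lambda$ be the region they cover for $t\ge t_0+\mu$. By finite propagation speed, $r_0(t)=R_1+t-t_0$, and the gas is undisturbed for $r\ge r_0(t)$.

The particle which starts at $R_1$ does not move before time $t_0$. So the particle which starts at $R$ lies in $r<R_1$ during $[t_0,t_0+\delta]$, if $\delta$ is small. It cannot overtake any $r_\mu$, since $c_s>0$. Thus $S=0$ in $\Lambda$.

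In $\Lambda$ we use the weighted Riemann invariants
\[
A=r^m\Big(\frac{c_s-1}{\gamma-1}+\frac v2\Big),\qquad
B=r^m\Big(\frac{c_s-1}{\gamma-1}-\frac v2\Big).
\]
They satisfy
\begin{gather}
A_t+(v+c_s)A_r=\frac mr(vA+c_sB),\label{A}\\
B_t+(v-c_s)B_r=\frac mr(vB-c_sA),\label{B}\\
v+c_s=1+r^{-m}\Big(\frac{\gamma+1}2A+\frac{\gamma-3}2B\Big).\label{speed}
\end{gather}
Let $\e$ be the maximum of $|A|$ and $|B|$ on $[t_0,t_0+\delta]\times\{R_1\}$. Then $\e\to0$ as $\delta\to0$. Moreover, $\e>0$. Indeed, if $v=0$ on this segment, then by (\ref{flux}) neither gas nor energy enters $r>R_1$ before $t_0+\delta$. This contradicts the choice of $t_0$.

Suppose that $|A|,|B|\le2\e$ in $\Lambda\cap\{t\le T\}$, as is true for $T$ near $t_0$. In this set $|v|+|c_s-1|\le C\e r^{-m}$, and so
\begin{equation}\label{lag}
0\le r_0(t)-r_\mu(t)\le\delta+C\e\,r_\mu(t)^{1/2}.
\end{equation}
Follow an incoming characteristic backward in time from a point of this set. Its radius increases, and it stays in $\Lambda$ until it meets $r_0$, where $B=0$. The time needed is at most the distance in (\ref{lag}). Thus (\ref{B}) gives
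\begin{equation}\label{Best}
|B|\le C\e(\delta+\e)r^{-1/2}.
\end{equation}
The right side of (\ref{A}) is then $O(\e(\delta+\e)r^{-3/2})$. With $A_\mu=A(t_0+\mu,R_1)$, we obtain
\begin{equation}\label{Aest}
|A(t,r_\mu(t))-A_\mu|\le C\e(\delta+\e).
\end{equation}
The constants do not depend on $T$ or $\delta$. Fix $\delta$ so small that $C(\delta+\e)\le1/20$. By continuity, (\ref{lag})--(\ref{Aest}) hold in all of $\Lambda$.

It follows from (\ref{Best}) that $\max|A_\mu|=\e$, while $A_0=0$. Choose $\mu_1<\mu_2$ such that
\[
|A_{\mu_1}|=\e/2,\qquad |A_{\mu_2}|=\e,\qquad |A_\mu|\ge\e/2\quad\hbox{on }[\mu_1,\mu_2].
\]
By (\ref{speed})--(\ref{Aest}), for large $t$ the derivative of $r_{\mu_1}-r_{\mu_2}$ has a fixed sign and modulus at least $\e t^{-m}/4$. Characteristics of a classical solution do not meet, and $m\le1$. Hence $r_{\mu_1}-r_{\mu_2}\to+\infty$.

Between these two curves $|A|\ge\e/3$, so the energy density satisfies $\eta\,r^{n-1}\ge c(A^2+B^2)\ge c\e^2/9$. Therefore $E(t)\to\infty$, which contradicts Lemma \ref{lem:basic}.
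\end{proof}

It remains to propagate this information toward the center. Put $f=\theta-1$. On compact subsets of $\{r>0\}$, the equations give
\[
v_r+f_t=O(|v|+|f|),\qquad f_r+\sigma^{-1}v_t=O(|v|+|f|).
\]
With $g=f^2+v^2/\sigma$ and $k=\sigma_*^{-1/2}$, it follows that
\[
g_r+(2fv/\sigma)_t=O(g),\qquad |2fv/\sigma|\le kg.
\]
Let $t_2=kR_1$ and define
\[
\Phi(r)=\int_{t_2-kr}^{t_2+kr}g(t,r)\,dt.
\]
Then $\Phi'\ge-C\Phi$ on each compact subinterval of $(0,R_1]$. Proposition \ref{prop:silent} gives $\Phi(R_1)=0$, so $\Phi=0$ on $(0,R_1]$. Thus $E(t_2)=0$. By Lemma \ref{lem:basic}, $E(0)=0$, and the data are static. \qed

\section{Proof of Lemma \ref{lem:ode}}\label{sec:ode}

For an integer $j\ge1$, solve (\ref{ode}) on $[0,j]$ with $Y(j)=Z(j)=1$. Since $(Z-Y)'=2\lambda(Z-Y)-aY$, we have
\[
Z(t)-Y(t)=\int_t^je^{-2\lambda(s-t)}a(s)Y(s)\,ds.
\]
Consider an interval $(t_1,j]$ on which $Y>0$. There $Z\ge Y$, so that $Z'\ge0$ and $Y'\le aY$. Integration from $t$ to $j$ gives
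\[
e^{-\alpha(t)}\le Y(t)\le Z(t)\le1.
\]
In particular $Y$ cannot reach zero, and these bounds hold on all of $[0,j]$.

Along a subsequence $j\to\infty$, the initial values $(Y(0),Z(0))$ converge. The corresponding solutions of the linear system (\ref{ode}) converge locally uniformly, and their limit satisfies the same bounds on $[0,\infty)$. \qed

\end{document}
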